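\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{times}

\newcommand{\s}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Pogorelov estimates without semi-convexity]
{Pogorelov estimates for sum-of-Hessians equations without semi-convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
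We prove Pogorelov interior estimates for admissible solutions of sum-of-Hessians equations of every order $2\leqslant k\leqslant n$, with a right-hand side depending on the gradient. This removes the dynamic semi-convexity hypothesis of Dong, Xu and Zhang. The same argument reduces the global $C^2$ estimate to the boundary; for the $k$-Hessian equation, this was known only for $k=2$ and for $2k\geqslant n$. When the right-hand side depends on $x$ alone, we obtain an estimate that requires no gradient bound, and for $k\geqslant4$ it holds with the optimal weight $(-u)^{k-1}$. The main tool is a monotonicity formula for the integral of $\s_{k+1}$.
\end{abstract}

\maketitle

\section{Introduction}

Solutions of the Monge-Amp\`ere equation in dimension $n\geqslant3$ satisfy no purely interior $C^2$ estimate. Pogorelov \cite{Po}, who found the counterexample, also found a substitute: if the solution vanishes on the boundary, then $(-u)|D^2u|$ is bounded. The $k$-Hessian equation
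\begin{equation}\label{khessian}
\s_k(D^2u)=\psi(x,u,Du)
\end{equation}
has similar singular solutions for $k\geqslant3$ \cite{Ur}, and Chou-Wang \cite{CW} proved a Pogorelov estimate for its admissible solutions when $\psi$ does not depend on $Du$.

For general $\psi$, even the global $C^2$ estimate has been a longstanding problem. Guan-Ren-Wang \cite{GRW} obtained it for convex solutions and for $k=2$, and Ren-Wang \cite{RW1,RW2} for $k=n-1$ and $k=n-2$; see also \cite{LT}. Pogorelov estimates were proved by Li-Ren-Wang \cite{LRW} for $(k+1)$-convex solutions, by Zhang \cite{Zhang} for semi-convex solutions, and by Tu \cite{Tu} for $k=n-1$. Recently Yan \cite{Yan} established the global estimate for curvature and Hessian equations when $2k\geqslant n$, and Yang \cite{Yang} independently proved the curvature estimate when $2k>n$. Both proofs rest on a concavity inequality which makes the logarithm of the largest eigenvalue almost a subsolution of the linearized equation. There is an obstruction to this when $2k<n$: for the solution $-|x|^{2-n/k}$ of $\s_k=0$, that logarithm is a strict supersolution. To our knowledge, the range $3\leqslant k<n/2$ has remained open.

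In this paper we prove the interior and the global estimate for all $k$. We work with the wider class of equations studied by Dong-Xu-Zhang \cite{DXZ}. Let $0\leqslant m<k$ and $2\leqslant k\leqslant n$, let $\Omega\subset\R^n$ be a bounded domain, and consider
\begin{equation}\label{eq1}
F(D^2u):=\s_k(D^2u)+\sum_{r=1}^m a_r\s_{k-r}(D^2u)=\psi(x,u,Du)\quad\text{in }\Omega,
\end{equation}
where $\psi\in C^2(\overline\Omega\times\R\times\R^n)$ and $\psi\geqslant\psi_0>0$. We always assume the Real Root Hypothesis of \cite{LRW2}:
\begin{enumerate}
\item[(RR)] the roots $y_1,\dots,y_m$ of $t^m+\sum_{r=1}^m(-1)^ra_rt^{m-r}$ are real.
\end{enumerate}
Put $N=n+m$ and $y=(y_1,\dots,y_m)$. As observed in \cite{DXZ}, $F(D^2u)=\s_k(\la(D^2u),y)$. We call $u$ \emph{admissible} if $(\la(D^2u),y)$ lies in the G{\aa}rding cone
\[
\Gamma_k=\{\la\in\R^N \;|\; \s_j(\la)>0,\ 1\leqslant j\leqslant k\}.
\]
For $m=0$ these are the $k$-admissible solutions of \eqref{khessian}. Below, $\|\psi\|_{C^2}$ is taken over the set where $|u|$ and $|Du|$ obey the assumed bounds.

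\begin{theorem}\label{thm1}
Let $2\leqslant k\leqslant n$, and let $u\in C^4(\Omega)\cap C(\overline\Omega)$ be an admissible solution of \eqref{eq1}. Let $w\in C^2(\Omega)\cap C(\overline\Omega)$ satisfy $(\la(D^2w),y)\in\overline\Gamma_k$ in $\Omega$ and $w\leqslant u$ on $\partial\Omega$. Suppose that $|u|+|w|+|Du|+|Dw|\leqslant\Lambda$. Then
\[
(w-u)^\alpha|D^2u|\leqslant C\quad\text{in }\{w>u\},
\]
where $\alpha$ and $C$ depend only on $n$, $k$, $m$, $|y|$, $\psi_0$, $\|\psi\|_{C^2}$ and $\Lambda$. In particular, if all $y_j\geqslant0$ and $u=0$ on $\partial\Omega$, then
\begin{equation}\label{pog1}
(-u)^\alpha|D^2u|\leqslant C\quad\text{in }\Omega.
\end{equation}
\end{theorem}

Estimate \eqref{pog1} is proved in \cite[Theorem 1.1]{DXZ} for $k\geqslant n-1$. For $k\leqslant n-2$ it is proved there under the dynamic semi-convexity condition $\la_{\min}(D^2u)\geqslant-\de\Delta u$ with $\de$ small. Theorem \ref{thm1} shows that this condition is unnecessary. It covers both of the alternative Conditions (1) and (2) of \cite{DXZ}. The first is admissibility together with $y_j\geqslant0$. The second implies admissibility and $a_r\geqslant0$; then $\prod_j(t+y_j)$ has nonnegative coefficients, and again $y_j\geqslant0$.

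Our second result concerns estimates that do not involve the gradient.

\begin{theorem}\label{thm2}
Let $2\leqslant k\leqslant n$, let all $y_j\geqslant0$, and let $\psi=\psi(x)$. If $u\in C^4(\Omega)\cap C(\overline\Omega)$ is an admissible solution of \eqref{eq1} with $u=0$ on $\partial\Omega$, then
\begin{equation}\label{pog2}
(-u)^\beta|D^2u|\leqslant C,\qquad
\beta=\begin{cases}k-1,&k\geqslant4,\\ 5,&k=3,\\ 4N,&k=2,\end{cases}
\end{equation}
where $C$ depends only on $n$, $k$, $m$, $|y|$, $\psi_0$, $\|\psi\|_{C^2}$ and $\diam\Omega$. No such estimate holds with $\beta<k-1$, already for $\s_k(D^2u)=1$.
\end{theorem}

With an unspecified large exponent, \eqref{pog2} was obtained in \cite[Theorem 1.2]{DXZ} under the restrictions described above. For $\s_k(D^2u)=1$, such an estimate was proved by Chu-Dinew \cite{CD} when $\s_{k+1}$ is bounded below, and by B. Wang \cite{BW} when $2k>n$. For the same equation and all $k$, Hu-Jiao \cite{HJ} bounded $D^2u$ on each set $\{u\leqslant-h\}$ without a gradient bound; they do not give a rate in $h$. We use their distance barrier, in a sharpened form. They also deduced the Liouville theorem for entire solutions with quadratic growth. Applied to the lift \eqref{lift} below, that theorem already covers $F(D^2u)=1$ with $y_j\geqslant0$, so we do not restate it.

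The proof of Theorem \ref{thm1} also gives the global estimate.

\begin{theorem}\label{thm3}
Let $2\leqslant k\leqslant n$, let $\Omega$ be a bounded Lipschitz domain, and let $u\in C^4(\Omega)\cap C^2(\overline\Omega)$ be an admissible solution of \eqref{eq1}. Then
\[
\sup_\Omega|D^2u|\leqslant C\Big(1+\sup_{\partial\Omega}|D^2u|\Big),
\]
where $C$ depends only on $n$, $k$, $m$, $|y|$, $\psi_0$, $\|\psi\|_{C^2}$, $\|u\|_{C^1}$ and $\Omega$.
\end{theorem}

\begin{remark}
As in \cite{DXZ}, the exponent $\alpha$ depends on the data. We do not claim that $\alpha$ is optimal, nor that $\beta$ is optimal for $k=2,3$. We do not treat the curvature equations of \cite{GRW,Yan,Yang}.
\end{remark}

We describe the argument for $m=0$. Consider a maximum point of the usual test function, built on $\log\Delta u$, and let $\la_k$ be the $k$-th largest eigenvalue of $D^2u$ there. If $\la_k\leqslant\de\Delta u$, a concavity inequality applies, as in \cite{Zhang,DXZ}. If $\la_k>\de\Delta u$, we do not argue at a single point. We show that $-\s_{k+1}(D^2u)$ is then comparable to $r^{-k-1}$ on a fixed portion of the ball of radius $r=1/\Delta u$. On the other hand, a monotonicity formula gives
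\[
r^{k+1-n}\int_{B_r}|\s_{k+1}(D^2u)|\leqslant\frac{C}{|\log r|}
\]
for every admissible function with bounded gradient and bounded $\s_k$. Hence $r$ cannot be small.

The paper is organized as follows. Section 2 collects notation and algebraic facts. Section 3 contains the concavity inequality, and Section 4 the monotonicity formula and its consequence for maximum points. Theorems \ref{thm1} and \ref{thm3} are proved in Section 5, and Theorem \ref{thm2} in Section 6.

\section{Preliminaries}

We write $(\la|i)$ and $(\la|ij)$ for $\la$ with the indicated entries deleted, and $q_j=\s_j/\s_{j-1}$. The symbol $\Gamma_j$ is used in any number of variables, and also for symmetric matrices; $\Gamma_0$ is the whole space.

\begin{lemma}\label{sigmak}
Let $2\leqslant k\leqslant N$ and $\la\in\Gamma_k$ with $\la_1\geqslant\dots\geqslant\la_N$. With $c=c(N)>0$, we have:
\begin{itemize}
\item[(1)] $(\la|i)\in\Gamma_{k-1}$, $|\la|<\s_1$, and $|\la_j|\leqslant N\la_k$ for $j\geqslant k$;
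\item[(2)] $\s_k^{1/k}$ is concave on $\Gamma_k$, and $q_k$ is concave on $\Gamma_{k-1}$;
\item[(3)] $\la_1\s_{k-1}(\la|1)\geqslant\frac kN\s_k$ and $\s_{k-1}^{k-1}\geqslant c\,\s_1\s_k^{k-2}$;
\item[(4)] $\s_{k-1}(\la|i)\geqslant c\,\s_{k-1}\geqslant c\,\la_1\cdots\la_{k-1}$ for $i\geqslant k$;
\item[(5)] if $j\geqslant1$ and $\mu\in\Gamma_{j-1}$, then $q_j(\mu)$ is at most the sum of the entries that remain when any $j-1$ entries of $\mu$ are deleted.
\end{itemize}
\end{lemma}

\begin{proof}
Items (1)--(4) are standard; see \cite{HS,LTr,Wang}. For $j\geqslant2$, Newton's inequality gives
\[
\s_{j-1}(\mu)\s_{j-1}(\mu|p)-\s_j(\mu)\s_{j-2}(\mu|p)
=\s_{j-1}(\mu|p)^2-\s_j(\mu|p)\s_{j-2}(\mu|p)\geqslant0.
\]
Thus $q_j(\mu)\leqslant q_{j-1}(\mu|p)$, and (5) follows by iteration.
\end{proof}

\begin{lemma}\label{elliptic}
Let $\la$ be as in Lemma \ref{sigmak}, with $\la_k\geqslant\de\s_1$ for some $\de>0$. Then there is $c=c(N,\de)>0$ such that, for all $i\neq j$,
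\[
\s_{k-1}(\la|i)\geqslant c\,\s_1^{k-1},\qquad \s_{k-2}(\la|ij)\geqslant c\,\s_1^{k-2}.
\]
\end{lemma}

\begin{proof}
By compactness, it suffices to prove that both quantities are positive when $\la\in\overline\Gamma_k$, $\s_1=1$ and $\la_k\geqslant\de$. Then $\mu=(\la|i)\in\overline\Gamma_{k-1}$ has at least $k-1$ nonzero entries. Hence the $(k-2)$-th derivative $g$ of $P(t)=\prod_p(1+t\mu_p)$ is nonconstant and real-rooted.

Suppose that $\s_{k-1}(\mu)=0$, that is, $g'(0)=0$. A multiple root of a derivative of a real-rooted polynomial is a root of the polynomial itself. Since $P(0)=1$, we get $g(0)\neq0$, so $g(0)>0$. Then $g''(0)=g(0)(\log g)''(0)<0$. This says that $\s_k(\la)=\s_k(\mu)<0$, a contradiction. Thus $\s_{k-1}(\mu)>0$. It follows that $\mu\in\Gamma_{k-1}$, and so $\s_{k-2}(\mu|j)>0$.
\end{proof}

The Newton tensors of a symmetric $N\times N$ matrix $A$ are $T_0=I$ and $T_j=\s_jI-AT_{j-1}$. They commute with $A$, and
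\[
\tr T_j=(N-j)\s_j,\qquad \tr(T_jA)=(j+1)\s_{j+1}.
\]
If $A$ is a Hessian, then every $T_j$ is divergence free \cite{Re}. If $A\in\Gamma_k$, then $T_0,\dots,T_{k-1}$ are positive definite, and $\tr(T_{k-1}B)\geqslant0$ for all $B\in\overline\Gamma_k$ \cite{Wang}. We set
\begin{equation}\label{energy}
\cE=\tr(T_{k-1}A^2)=\s_1\s_k-(k+1)\s_{k+1},
\end{equation}
which is positive on $\Gamma_k$.

Given an admissible $u\in C^4$, define its lift to $\R^N$ by
\begin{equation}\label{lift}
U(x,z)=u(x)+\frac12\sum_{j=1}^my_jz_j^2.
\end{equation}
Functions of $x$ are regarded as functions of $(x,z)$. We use the notation
\[
A=D^2U\in\Gamma_k,\quad H=\s_1(A),\quad f=\s_k(A)=F(D^2u),\quad \cL=F^{ij}\partial_{ij},
\]
where $(F^{ij})=T_{k-1}(A)$. The eigenvalues of $A$ are $\la_1\geqslant\dots\geqslant\la_N$. Note that $|D^2u|\leqslant|A|\leqslant H$. Differentiating $\s_k(A)=f$ gives
\begin{equation}\label{diff}
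\cL u_l=f_l,\qquad \cL u_{pq}=f_{pq}-\s_k^{ij,rs}u_{ijp}u_{rsq}.
\end{equation}
At a point where $A$ is diagonal, write $F_i=F^{ii}$. For $p\neq q$, let $F_{pq}>0$ be $\s_{k-2}$ of the diagonal entries other than $A_{pp}$ and $A_{qq}$. Then
\begin{equation}\label{LH}
\cL H=\Delta f+\cQ,\qquad
\cQ=\sum_l\sum_{p\neq q}F_{pq}\big(u_{pql}^2-u_{ppl}u_{qql}\big).
\end{equation}
If $(\la(D^2w),y)\in\overline\Gamma_k$ and $B$ is the Hessian of the lift of $w$, then
\begin{equation}\label{Lw}
\cL(w-u)=\tr\big(T_{k-1}(B-A)\big)\geqslant-kf.
\end{equation}

Finally, let $R,h>0$ and $\varrho=R^2/h$. The function
\begin{equation}\label{scale}
\tilde u(x)=h^{-1}u(x_0+Rx)
\end{equation}
is admissible for the roots $\tilde y=\varrho y$. With $\tilde\varphi(x)=\varphi(x_0+Rx)$, we have at corresponding points
\begin{equation}\label{scale2}
\tilde H=\varrho H,\qquad \tilde f=\varrho^kf,\qquad
\tilde\cL\tilde\varphi=\varrho^{k-1}R^2\cL\varphi.
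\end{equation}

\section{A Concavity Lemma for the Trace}

The next lemma plays the role of the concavity inequalities for the largest eigenvalue in \cite{Zhang} and \cite[Lemma 3.1]{DXZ}. We need a version for the trace, because Section 4 requires control of all third derivatives. For $k=2$, a trace inequality under dynamic semi-convexity is due to Shankar-Yuan \cite{SY}. Our proof uses the recursion for $q_k$ from Huisken-Sinestrari \cite{HS}.

\begin{lemma}\label{key}
There is $C_0=C_0(N)$ with the following property. Let $\la$ be as in Lemma \ref{sigmak}, and put $F_i=\s_{k-1}(\la|i)$, $F_{pq}=\s_{k-2}(\la|pq)$ and $s_i=\s_k/F_i$. Then $0<s_i<\s_1$, and for all $i$ and all $\xi\in\R^N$,
\begin{equation}\label{keyineq}
-\sum_{p\neq q}F_{pq}\xi_p\xi_q+\frac2{\s_k}\Big(\sum_pF_p\xi_p\Big)^2+2\sum_{p\neq i}F_{ip}\xi_p^2
\geqslant\frac{F_i}{\vartheta_i}\Big(\sum_p\xi_p\Big)^2,
\end{equation}
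where
\begin{equation}\label{theta}
\vartheta_i=\frac k{k+1}s_i+\frac{k+1}{2k}(\s_1-s_i)+C_0\la_k.
\end{equation}
\end{lemma}

\begin{proof}
Fix $i$, and let $Q$ be the left side of \eqref{keyineq}. In this proof, sums run over $p\neq i$, and primes denote derivatives along $\la+t\xi$ at $t=0$. Put
\[
\mu=(\la|i),\quad a=\s_{k-1}(\mu)=F_i,\quad q=q_k(\mu),\quad s=\la_i+q,\quad r=\s_1(\mu)-q.
\]
Then $\s_k=as$, so $s=s_i>0$, and $\s_1=s+r$. The functions
\[
d_p=\frac a{F_{ip}}=\la_p+q_{k-1}(\mu|p)
\]
are positive and concave by Lemma \ref{sigmak} (1), (2). The elementary identities for $\s_{k-1}(\mu)$ read
\begin{equation}\label{ident}
\sum\frac{\la_p}{d_p}=k-1,\qquad \sum\frac{\la_p^2}{d_p}=\s_1(\mu)-kq.
\end{equation}
In particular,
\begin{equation}\label{kr}
kr=(k-1)\s_1(\mu)+\sum\frac{\la_p^2}{d_p}>0,
\end{equation}
which proves $s_i<\s_1$.

The concavity of $a^{1/(k-1)}$ gives $-(\log a)''\geqslant\frac1{k-1}(a'/a)^2$. Differentiating $\log\s_k=\log a+\log s$ twice, we find
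\[
\begin{aligned}
-\frac{\s_k''}{\s_k}+2\Big(\frac{\s_k'}{\s_k}\Big)^2
&\geqslant\Big(\frac{\s_k'}{\s_k}\Big)^2+\frac1{k-1}\Big(\frac{a'}a\Big)^2+\Big(\frac{s'}s\Big)^2-\frac{q''}s\\
&\geqslant\frac{k+1}k\Big(\frac{s'}s\Big)^2-\frac{q''}s.
\end{aligned}
\]
The last step is the Cauchy-Schwarz inequality applied to $s'/s=\s_k'/\s_k-a'/a$. Multiplying by $s$, we obtain
\begin{equation}\label{QJ}
\frac Qa\geqslant\frac{k+1}k\frac{(s')^2}s+J,\qquad J:=-q''+2\sum\frac{\xi_p^2}{d_p}\geqslant0.
\end{equation}

\textit{\textbf{Claim}:} We have
\begin{equation}\label{claim}
(r')^2\leqslant\Big(\frac{k+1}{2k}r+C_0\la_k\Big)J.
\end{equation}
Since $\xi_1+\dots+\xi_N=s'+r'$, inequality \eqref{keyineq} follows from \eqref{QJ}, \eqref{claim} and Cauchy-Schwarz. It remains to prove the claim.

Suppose first that $i\geqslant k$. We have
\[
\frac{\partial r}{\partial\la_p}=1-\frac{\s_{k-1}(\mu|p)-q\,\s_{k-2}(\mu|p)}a=\frac{\la_p+q}{d_p}.
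\]
As $q''\leqslant0$, Cauchy-Schwarz and \eqref{ident} give
\[
(r')^2\leqslant\frac J2\sum\frac{(\la_p+q)^2}{d_p}=\frac J2\Big(r+(k-1)q+q^2\sum\frac1{d_p}\Big).
\]
By $s>0$ and Lemma \ref{sigmak} (5), $-\la_k<q\leqslant N\la_k$. By Lemma \ref{sigmak} (1) and (4), $F_{ip}\leqslant C\la_1\cdots\la_{k-2}$ and $a\geqslant c\la_1\cdots\la_{k-1}$, so that $d_p\geqslant c\la_k$. Hence $(r')^2\leqslant\frac12(r+C\la_k)J$, which implies \eqref{claim}.

Suppose now that $i<k$. With $\zeta_p=\xi_p-\la_pd_p'/d_p$, we have
\[
\Big(\frac{\la_p^2}{d_p}\Big)'=\frac{\la_p(\xi_p+\zeta_p)}{d_p},\qquad
\Big(\frac{\la_p^2}{d_p}\Big)''=\frac{2\zeta_p^2}{d_p}-\frac{\la_p^2d_p''}{d_p^2}\geqslant\frac{2\zeta_p^2}{d_p}.
\]
Therefore \eqref{ident} and \eqref{kr} yield
\[
J\geqslant\sum\frac2{d_p}\Big(\xi_p^2+\frac{\zeta_p^2}k\Big),\qquad
kr'=\sum\Big[\Big(k-1+\frac{\la_p}{d_p}\Big)\xi_p+\frac{\la_p}{d_p}\zeta_p\Big].
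\]
By Cauchy-Schwarz,
\[
(kr')^2\leqslant\frac J2\Big[(k-1)^2\sum d_p+2(k-1)\s_1(\mu)+(k+1)\sum\frac{\la_p^2}{d_p}\Big].
\]
The vector $(\mu|p)$ contains at most $k-2$ of the entries $\la_1,\dots,\la_{k-1}$. So Lemma \ref{sigmak} (5) gives $d_p\leqslant\la_p+N\la_k$. By \eqref{kr}, the bracket is then at most $(k+1)kr+C\la_k$. This proves \eqref{claim}.
\end{proof}

\begin{corollary}\label{jacobi}
Let $u\in C^4$ be admissible. At a point where $A$ is diagonal,
\begin{equation}\label{jac}
\cL\log H\geqslant\sum_i\Big(\frac H{\vartheta_i}-1\Big)F_i\frac{H_i^2}{H^2}+\frac1H\Big(\Delta f-\frac{2|Df|^2}f\Big),
\end{equation}
where $\vartheta_i$ is given by \eqref{theta} with $s_i=f/F_i$. If $\la_k\leqslant\de_0H$, where $\de_0=1/(4kC_0)$, then $H/\vartheta_i-1\geqslant1/(4k)$ for all $i$.
\end{corollary}

\begin{proof}
Among the terms $F_{pq}u_{pql}^2$ in \eqref{LH}, keep only those with $l\in\{p,q\}$. Their sum is $2\sum_i\sum_{p\neq i}F_{ip}u_{ppi}^2$. Apply Lemma \ref{key} with $\xi_p=u_{ppi}$ and sum over $i$. This gives $\cQ+2|Df|^2/f\geqslant\sum_iF_iH_i^2/\vartheta_i$, which is \eqref{jac}. Both $\frac k{k+1}$ and $\frac{k+1}{2k}$ are at most $1-\frac1{2k}$. So $\vartheta_i\leqslant(1-\frac1{4k})H$ when $\la_k\leqslant\de_0H$.
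\end{proof}

\section{A Monotonicity Formula}

In this section $B_t$ is the ball of radius $t$ about the origin. The next lemma is modelled on the monotonicity formula for harmonic maps \cite{Pr}. The density $\cE$ in \eqref{energy} plays the part of the energy density of the map $DU$, and $T_{k+1}$ that of the stress-energy tensor. The boundary hypotheses are void when $G=B_1$, and are needed only for Theorem \ref{thm3}.

\begin{lemma}\label{decay}
Let $G\subset\R^N$ be a Lipschitz domain containing $0$, and let $U\in C^3(G)\cap C^2(\overline G)$ satisfy $A=D^2U\in\Gamma_k$. Suppose that $|DU|\leqslant K$ and $\s_k(A)\leqslant K$ in $G\cap B_1$. Suppose also that $|A|\leqslant K$ on $\partial G\cap B_1$, and that $\mathcal H^{N-1}(\partial G\cap B_t)\leqslant Kt^{N-1}$ for $t\leqslant1$. Then
\[
r^{k+1-N}\int_{G\cap B_r}\cE\leqslant\frac{C(N,K)}{|\log r|}\qquad\text{for }0<r\leqslant4^{-k-1}.
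\]
\end{lemma}

\begin{proof}
All integrals are over $G$. Fix a smooth nonincreasing function $\zeta$ with $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$. For $X\in\R^N$ put
\[
\zeta_t(X)=\zeta(|X|/t),\qquad \omega_t=t\,\partial_t\zeta_t\geqslant0,\qquad \nu=X/|X|.
\]
Then $D\zeta_t=-\omega_t\nu/|X|$, and $\omega_t$ is bounded and supported in $\{t\leqslant|X|\leqslant2t\}$.

We begin with a standard local bound (cf. \cite{TW}). For $1\leqslant j\leqslant k-1$ we have $j\s_j=\dv(T_{j-1}DU)$ and $0<T_{j-1}\leqslant N\s_{j-1}I$. The divergence theorem gives
\[
\int\zeta_t\s_j\leqslant\frac Ct\int_{B_{2t}}\s_{j-1}+Ct^{N-1},
\]
where the last term comes from $\partial G$. By induction,
\begin{equation}\label{mass}
\int_{B_t}\s_j\leqslant Ct^{N-j}\qquad\text{for }0\leqslant j\leqslant k-1,\quad t\leqslant2^{-j-1}.
\end{equation}

For $t\leqslant2^{-k-1}$ define
\[
\Theta(t)=-t^{k+1-N}\int\zeta_t\s_{k+1},\qquad
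\mathcal D(t)=t^{k+1-N}\int\omega_t\,T_{k-1}(A\nu,A\nu)\geqslant0.
\]
Since $T_{k+1}$ is divergence free,
\[
\dv(\zeta_tT_{k+1}X)=(N-k-1)\zeta_t\s_{k+1}-\omega_tT_{k+1}(\nu,\nu).
\]
The flux of $\zeta_tT_{k+1}X$ through $\partial G$ is $O(t^N)$. Moreover,
\[
T_{k+1}=\s_{k+1}I-\s_kA+AT_{k-1}A,
\]
and $\int\omega_t\s_k|A|\leqslant Ct^{N-1}$ by $|A|\leqslant\s_1$ and \eqref{mass}. We obtain the monotonicity formula
\begin{equation}\label{mono}
t\,\Theta'(t)=t^{k+1-N}\int\big[(N-k-1)\zeta_t-\omega_t\big]\s_{k+1}=\mathcal D(t)+O(t^k).
\end{equation}

Next we bound $\Theta$ by $\mathcal D$. From $(k+1)\s_{k+1}=\dv(T_kDU)$ and $T_k=\s_kI-AT_{k-1}$, we get
\[
(k+1)\Theta(t)=t^{k+1-N}\int\frac{\omega_t}{|X|}\,T_{k-1}(A\nu,DU)+O(t^k).
\]
By \eqref{mass},
\[
\int\frac{\omega_t}{|X|^2}\,T_{k-1}(DU,DU)\leqslant\frac C{t^2}\int_{B_{2t}}\s_{k-1}\leqslant Ct^{N-k-1}.
\]
Since $T_{k-1}>0$, the Cauchy-Schwarz inequality gives
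\begin{equation}\label{reverse}
\Theta(t)\leqslant C\,\mathcal D(t)^{1/2}+Ct^k.
\end{equation}

Let $M(t)=\int_0^t\mathcal D(\tau)\,d\tau/\tau$, which is nondecreasing. Since $A$ is bounded near $0$, $M$ is finite and $\Theta(0+)=0$. Hence \eqref{mono} gives $\Theta=M+O(t^k)$, and \eqref{reverse} becomes
\[
M(t)\leqslant C_1\big(tM'(t)\big)^{1/2}+C_1t^k.
\]
If $M(r)\geqslant2C_1r^{k/2}$, then $M^2\leqslant4C_1^2\,tM'$ on $[r,\sqrt r]$. Integrating $M'/M^2$ over this interval yields $M(r)\leqslant8C_1^2/|\log r|$. So $M(r)\leqslant C/|\log r|$ in either case. Finally, by \eqref{energy} and \eqref{mass},
\[
r^{k+1-N}\int\zeta_r\cE\leqslant(k+1)\Theta(r)+Cr^k\leqslant\frac C{|\log r|}.\qedhere
\]
\end{proof}

We now bound $H$ at those maximum points where Corollary \ref{jacobi} gives no information. To pass from one point to a set of positive measure, we slide paraboloids as in the Alexandrov-Bakelman-Pucci method (cf. \cite{Sa}). We first perturb the test function, so that every contact point lies where the equation is uniformly elliptic.

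\begin{proposition}\label{maxpoint}
Let $G\subset\R^n$ be a Lipschitz domain containing $0$, let $u\in C^4(G)\cap C^2(\overline G)$ be admissible, and let $\varphi\in C^2(G\cap B_1)$. Suppose that in $G\cap B_1$
\begin{equation}\label{hyp}
\begin{gathered}
|y|+|Du|+f+|\varphi|\leqslant K,\\
|D\varphi|\leqslant K(1+H),\qquad \cL\varphi\geqslant-K(1+H)^{k+1},\\
|Df|^2\leqslant Kf(1+H)^2,\qquad |D^2f|\leqslant K\big((1+H)^2+|D^3u|\big).
\end{gathered}
\end{equation}
Suppose also that $|D^2u|\leqslant K$ on $\partial G\cap B_1$, and that $\mathcal H^{n-1}(\partial G\cap B_t)\leqslant Kt^{n-1}$ for $t\leqslant1$. If $W=\log H+\varphi$ attains its maximum over $G\cap B_1$ at $0$, and $\la_k(0)\geqslant\de H(0)$ with $\de>0$, then
\[
H(0)\leqslant C(N,K,\de).
\]
\end{proposition}

\begin{proof}
Constants depend only on $N$, $K$ and $\de$. We may assume that $H_0=H(0)$ is large. Put $r=1/H_0$.

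Fix a smooth function $\chi_0$ on symmetric $N\times N$ matrices, with values in $[0,1]$, equal to $1$ where $\la_k\geqslant\de$ and to $0$ where $\la_k\leqslant\de/2$. For $\tau\in(0,1)$ to be chosen, set
\[
\chi=\chi_0(A/H),\qquad Z=W-W(0)+\tau\chi.
\]
Then $Z\leqslant\tau=Z(0)$. On the set $\{Z>0\}$ we have $\chi>0$ and $W(0)-1\leqslant W\leqslant W(0)$. Therefore
\begin{equation}\label{good}
\la_k\geqslant\frac\de2H,\qquad e^{-2K-1}H_0\leqslant H\leqslant e^{2K}H_0\qquad\text{on }\{Z>0\}.
\end{equation}
In particular $H\geqslant1$ there. By Lemma \ref{elliptic},
\begin{equation}\label{unif}
cH^{k-1}I\leqslant(F^{ij})\leqslant CH^{k-1}I\qquad\text{on }\{Z>0\}.
\end{equation}

\textit{\textbf{Claim 1}:} For a suitable $\tau=\tau(N,K,\de)$, we have
\begin{equation}\label{LZ}
\cL Z\geqslant-CH^{k-1}\big(H^2+|DZ|^2\big)\qquad\text{on }\{Z>0\}.
\end{equation}

Diagonalize $A$ at a point of $\{Z>0\}$, and let $S=|D^3u|/H^2$. By \eqref{LH}, the concavity of $\s_k^{1/k}$ and Lemma \ref{elliptic},
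\[
\cQ\geqslant cH^{k-2}\sum_l\sum_{p\neq q}u_{pql}^2-\frac{|Df|^2}f.
\]
The sum contains every third derivative except the $u_{lll}$. These are controlled by \eqref{unif} and the equation $F_lu_{lll}=f_l-\sum_{p\neq l}F_pu_{ppl}$. Hence $\cQ\geqslant cH^{k+2}S^2-CH^2$, and \eqref{hyp} gives
\[
\cL\log H\geqslant H^{k+1}\big(cS^2-C(1+S)\big)-CH^{k-1}|D\log H|^2.
\]
As a function of $A\in\Gamma_k$, $\chi$ has first derivatives $O(H^{-1})$ and second derivatives $O(H^{-2})$, because $|A|\leqslant H$. So \eqref{diff} and \eqref{hyp} imply
\[
|D\chi|\leqslant CHS,\qquad |\cL\chi|\leqslant CH^{k+1}(1+S^2).
\]
Also $|D\log H|\leqslant|DZ|+CH+C\tau HS$. Altogether,
\[
\cL Z\geqslant H^{k+1}\big((c-C\tau)S^2-C(1+S)\big)-CH^{k-1}|DZ|^2,
\]
with $c$ and $C$ independent of $\tau$. Choosing $\tau\leqslant c/(2C)$ proves Claim 1.

\textit{\textbf{Claim 2}:} There is a compact set $\Sigma\subset\{Z>0\}\cap B_r$ with $|\Sigma|\geqslant cr^n$.

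We have $H\leqslant C$ on $\partial G\cap B_1$, and $H_0$ is large. So \eqref{good} shows that $\{Z\geqslant\tau/2\}\cap\overline B_r$ is a compact subset of $G$. For $b\in\overline B_{r/4}$, consider
\[
Z(x)-\frac{4\tau}{r^2}|x-b|^2,\qquad x\in G\cap\overline B_r.
\]
This function is at least $3\tau/4$ at $0$, and is negative on $\partial B_r$. It therefore attains its maximum, and does so only at points of $G\cap B_r$ where $Z\geqslant3\tau/4$. Let $\Sigma$ be the compact set of all these points, as $b$ varies. At such a point,
\[
b=x-\frac{r^2}{8\tau}DZ(x),\qquad |DZ|\leqslant CH_0,\qquad D^2Z\leqslant8\tau H_0^2I.
\]
Together with \eqref{good}, \eqref{unif} and \eqref{LZ}, this gives $|D^2Z|\leqslant CH_0^2$ on $\Sigma$. Thus the map $x\mapsto x-r^2DZ(x)/(8\tau)$ sends $\Sigma$ onto $\overline B_{r/4}$, and its Jacobian is at most $C$ on $\Sigma$. Claim 2 follows from the area formula.

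On $\Sigma$ we have $\cE\geqslant cH^{k-1}|A|^2\geqslant cr^{-k-1}$. The set $\Sigma\times\{|z|<r\}$ lies in the ball of radius $2r$ in $\R^N$, and has measure at least $cr^N$. The lift $U$ satisfies the hypotheses of Lemma \ref{decay} on $G\times\R^m$, with $C$ in place of $K$. Hence $c\leqslant C/|\log 2r|$, which bounds $H_0=1/r$.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm3}}

Here $f=\psi(x,u,Du)\geqslant\psi_0$. By the chain rule,
\begin{equation}\label{chain}
\begin{gathered}
|Df|\leqslant C(1+H),\qquad |D^2f|\leqslant C\big((1+H)^2+|D^3u|\big),\\
\Big|f_l-\sum_j\psi_{p_j}u_{jl}\Big|\leqslant C,\qquad
\Delta f\geqslant\sum_l\psi_{p_l}H_l-C(1+H)^2.
\end{gathered}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm1}]
We may replace $w$ by $w-t$ and $\Omega$ by a component of $\{w-t>u\}$, and let $t\downarrow0$ at the end. So we assume that $u$ is $C^4$ near $\overline\Omega$, and that $\eta=w-u$ is positive in $\Omega$ and vanishes on $\partial\Omega$. We have $\eta\leqslant\Lambda$ and $|D\eta|\leqslant\Lambda$. We use the test function of \cite{DXZ}, with the trace in place of the largest eigenvalue:
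\[
W=\log H+\alpha\log\eta+\frac L2|Du|^2.
\]
The constants $L$ and $\alpha\geqslant1$ are fixed in \eqref{choice}. Let $x_0\in\Omega$ be a maximum point of $W$. It suffices to show that
\begin{equation}\label{goal}
\eta H\leqslant C\quad\text{at }x_0.
\end{equation}
We may assume that $D^2u(x_0)$ is diagonal and that $H(x_0)>1+N|y|$.

\textit{Case 1: $\la_k\leqslant\de_0H$ at $x_0$.} All sums are over $1\leqslant i\leqslant n$. At $x_0$,
\begin{equation}\label{cri}
\frac{H_i}H+\alpha\frac{\eta_i}\eta+Lu_iu_{ii}=0.
\end{equation}
By Corollary \ref{jacobi}, \eqref{diff}, \eqref{Lw} and \eqref{chain},
\begin{equation}\label{hess}
\begin{aligned}
0\geqslant\cL W\geqslant{}&\frac1{4k}\sum F_i\frac{H_i^2}{H^2}-\alpha\sum F_i\frac{\eta_i^2}{\eta^2}+L\sum F_iu_{ii}^2\\
&+\sum\psi_{p_i}\Big(\frac{H_i}H+Lu_iu_{ii}\Big)-C_1H-CL-\frac{\alpha kf}\eta,
\end{aligned}
\end{equation}
where $C_1$ and $C$ do not depend on $L$ or $\alpha$. By \eqref{cri}, the sum containing $\psi_{p_i}$ is at least $-C\alpha/\eta$, and
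\[
\alpha\frac{\eta_i^2}{\eta^2}\leqslant\frac2\alpha\Big(\frac{H_i^2}{H^2}+L^2\Lambda^2u_{ii}^2\Big).
\]
Since $\la_1\geqslant H/N>|y|$, $\la_1$ is an eigenvalue of $D^2u$. Lemma \ref{sigmak} (3) then gives $\sum F_iu_{ii}^2\geqslant k\psi_0H/N^2$. Choose
\begin{equation}\label{choice}
L=\frac{2N^2(C_1+1)}{k\psi_0},\qquad \alpha=\max\{8k,\,4L\Lambda^2\}.
\end{equation}
Then \eqref{hess} yields $0\geqslant H-CL-C\alpha/\eta$, and \eqref{goal} follows.

\textit{Case 2: $\la_k>\de_0H$ at $x_0$.} Let $R=\eta(x_0)/(2\Lambda)\leqslant1/2$. Then $\overline B_R(x_0)\subset\Omega$, and $\Lambda R\leqslant\eta\leqslant3\Lambda R$ in this ball. There the function
\[
\varphi=\alpha\log\frac\eta{\eta(x_0)}+\frac L2|Du|^2
\]
is bounded by $C$. By \eqref{diff}, \eqref{Lw} and \eqref{chain}, it satisfies
\[
|D\varphi|\leqslant C\Big(\frac1R+H\Big),\qquad
\cL\varphi\geqslant-C\Big(\frac1R+\frac{H^{k-1}}{R^2}+H\Big).
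\]
Rescale by \eqref{scale} with $h=R$, so that $\varrho=R$. By \eqref{scale2} and \eqref{chain}, $\tilde u$ and $\tilde\varphi$ satisfy \eqref{hyp} on $G=B_1$, with $K$ depending only on the data. Proposition \ref{maxpoint} gives $RH(x_0)\leqslant C$, which is \eqref{goal}.

For the last assertion of the theorem, note that $w=0$ is allowed when all $y_j\geqslant0$. Moreover $u<0$ in $\Omega$. Indeed, at an interior maximum of $u$ we would have $(0,y)\in\Gamma_k$, whereas $\s_k(0,y)=0$ because $m<k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
Let $x_0$ be a maximum point of $\log H+\varphi$ on $\overline\Omega$, where $\varphi=\frac L2|Du|^2$ and $L$ is as in \eqref{choice}. Put $R=(1+\sup_{\partial\Omega}|D^2u|)^{-1}$. We must show that $RH(x_0)\leqslant C$. This is clear if $x_0\in\partial\Omega$ or $H(x_0)\leqslant1+N|y|$, so we exclude these cases.

If $\la_k\leqslant\de_0H$ at $x_0$, then \eqref{cri} and \eqref{hess} hold without the terms containing $\alpha$. They give $H(x_0)\leqslant CL$.

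Otherwise, rescale by \eqref{scale} with $h=R$, and let $G=R^{-1}(\Omega-x_0)$. As before, \eqref{hyp} holds, and now $|D^2\tilde u|\leqslant1$ on $\partial G$. A bounded Lipschitz domain satisfies $\mathcal H^{n-1}(\partial\Omega\cap B_t(x))\leqslant C_\Omega t^{n-1}$ for all $x$ and $t$, and this bound is invariant under scaling. So Proposition \ref{maxpoint} gives $RH(x_0)\leqslant C$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

Assume that $0\in\Omega$, and let $\ell=\diam\Omega$. With $\beta$ as in \eqref{pog2}, put
\[
\gamma=\frac2{\beta+1},\qquad \theta=\frac1k\Big(2-\frac1N\Big).
\]
Thus $\gamma=2/k$ for $k\geqslant4$. In all cases,
\begin{equation}\label{exponents}
\gamma\leqslant\frac2k,\qquad \gamma<1-\theta,\qquad \beta\geqslant k-1,\qquad 1+\frac1\beta<\frac{2k}{k+1}.
\end{equation}
The following lemma is due to Hu-Jiao \cite{HJ}, who have a slightly better constant. We include a proof for completeness.

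\begin{lemma}\label{transform}
Let $v\in\Gamma_{k-1}\subset\R^{N-1}$ with all $v_i<1$, and let $\mu_i=v_i/(1-v_i)$. Then $(\mu,\theta)\in\overline\Gamma_k$.
\end{lemma}

\begin{proof}
Let $P(t)=\prod_i(1+t\mu_i)$. For $0\leqslant t\leqslant1$, the vector $\mu(t)$ with entries $\mu_i/(1+t\mu_i)\geqslant v_i$ lies in $\Gamma_{k-1}$. Hence $P^{(j)}(t)=j!\,P(t)\s_j(\mu(t))>0$ for $j\leqslant k-1$. The polynomial $g=P^{(k-2)}$ is real-rooted, so we may write $g(t)=g(0)\prod_{i=1}^N(1+tb_i)$, with some $b_i$ equal to zero. Since $g,g'>0$ on $[0,1]$, we have $b_i>-1$ and $\sum b_i/(1+b_i)>0$. With $S=\sum b_i$, it follows that
\[
\sum\frac{b_i^2}{1+b_i}<S,\qquad \sum\frac1{1+b_i}<N.
\]
The second inequality gives $\sum_{j\neq i}(1+b_j)\geqslant(N-1)^2/N$, that is, $1+b_i\leqslant S+k\theta$. The first then gives $\sum b_i^2\leqslant S(S+k\theta)$. Therefore
\[
\frac{k\s_k(\mu)}{\s_{k-1}(\mu)}=\frac{g''(0)}{g'(0)}=\frac{S^2-\sum b_i^2}S\geqslant-k\theta.
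\]
Thus $\s_k(\mu,\theta)\geqslant0$. As $\mu\in\Gamma_{k-1}$, the lemma follows.
\end{proof}

For $\s_k(D^2u)=1$, the first estimate below is proved in \cite{HJ} with an exponent smaller than $1/k$. To reach $2/k$, we multiply the power of the distance by a concave quadratic, as in Caffarelli's barrier for the Monge-Amp\`ere equation \cite{Caf}.

\begin{lemma}\label{holder}
Under the hypotheses of Theorem \ref{thm2},
\[
0<-u\leqslant C\dist(\cdot,\partial\Omega)^\gamma,\qquad |Du|\leqslant C(-u)^{1-1/\gamma}\qquad\text{in }\Omega.
\]
\end{lemma}

\begin{proof}
We saw in Section 5 that $u<0$. Discarding the roots $y_j=0$ changes neither $F$ nor admissibility, and can only decrease $\theta$. So, keeping $\gamma$ fixed, we may assume that all $y_j>0$. For small $t>0$, the set $G=\{U<-t\}$ is then nonempty and compactly contained in $\Omega\times\R^m$. Let $d=\dist(\cdot,\partial G)$. Note that $d(x,z)\leqslant\dist(x,\partial\Omega)\leqslant\ell$ in $G$.

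Let $g(x)=C_2-|x|^2/2$, with $C_2$ so large that
\begin{equation}\label{g}
\gamma(1-\gamma-\theta)\,g\geqslant2\ell^2+1\quad\text{in }\Omega.
\end{equation}
Since $\gamma<1$, the quotient $-(U+t)/(gd^\gamma)$ tends to zero at $\partial G$. So it attains its maximum $M>0$ at some $X_0\in G$. Define $\rho\in C^4(G)$ by
\[
U+t=-Mg\rho^\gamma.
\]
Then $\rho\leqslant d$, with equality at $X_0$. Put $d_0=d(X_0)$, and let $Y\in\partial G$ be a nearest point to $X_0$.

As $\Delta U>0$, Hopf's lemma gives $DU(Y)\neq0$. Hence $\partial G$ is a regular level set near $Y$, with outer normal $e_N=(Y-X_0)/d_0$. Its principal curvature vector $\kappa$ at $Y$ lies in $\Gamma_{k-1}$, because $|DU|^j\s_j(\kappa)=T_j(e_N,e_N)>0$ for $j\leqslant k-1$. Complete $e_N$ to an orthonormal basis by principal directions. Near $Y$, the set $\partial G$ consists of the points
\[
Y(s)=X_0+\Big(s,\ d_0-\frac12\sum\kappa_is_i^2+o(|s|^2)\Big),\qquad s\in\R^{N-1}.
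\]
Expand the inequality $\rho(X_0+\tau\xi)\leqslant|X_0+\tau\xi-Y(\tau s)|$ to second order in $\tau$. At $X_0$ we obtain $D\rho=-e_N$ and
\[
D^2\rho(\xi,\xi)\leqslant\sum_{i<N}\Big(\frac{(\xi_i-s_i)^2}{d_0}-\kappa_is_i^2\Big)\qquad\text{for all }\xi,s.
\]
The right side is thus bounded below in $s$ for every $\xi$, which forces $d_0\kappa_i<1$. Minimizing in $s$, we get
\[
-D^2\rho\geqslant\frac1{d_0}\diag(\mu,0),\qquad \mu_i=\frac{d_0\kappa_i}{1-d_0\kappa_i}.
\]

Let $\Pi$ be the orthogonal projection onto $\R^n\times\{0\}$. Then $D^2g=-\Pi$ and $|Dg\cdot\xi|\leqslant\ell|\Pi\xi|$. Using \eqref{g}, we find at $X_0$
\[
\begin{aligned}
\frac{A(\xi,\xi)}M
&\geqslant\gamma g\,d_0^{\gamma-2}\Big(\sum_{i<N}\mu_i\xi_i^2+(1-\gamma)\xi_N^2\Big)
-2\ell d_0^{\gamma-1}|\xi_N||\Pi\xi|+d_0^\gamma|\Pi\xi|^2\\
&\geqslant\gamma g\,d_0^{\gamma-2}\Big(\sum_{i<N}\mu_i\xi_i^2+\theta\xi_N^2\Big)+B(\xi,\xi),
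\end{aligned}
\]
where $B=d_0^{\gamma-2}e_N\otimes e_N+\frac12d_0^\gamma\Pi\geqslant0$. By Lemma \ref{transform}, $A-MB\in\overline\Gamma_k$. Hence $\s_k(A)\geqslant M^k\s_k(B)$. The largest eigenvalue of $B$ is at least $d_0^{\gamma-2}$, and its $n\geqslant k$ largest eigenvalues are at least $d_0^\gamma/2$. Since $k\gamma\leqslant2$,
\[
\sup\psi\geqslant2^{1-k}M^kd_0^{k\gamma-2}\geqslant2^{1-k}M^k\ell^{k\gamma-2}.
\]
So $M\leqslant C$. Setting $z=0$ and letting $t\downarrow0$ proves the first estimate.

For the second, we use the interior gradient estimate of Trudinger and Chou-Wang \cite{Tr,CW} (see also \cite{Wang}): if $V\in C^3(B_1)$ and $D^2V\in\Gamma_k$, then $|DV(0)|$ is bounded in terms of the dimension, $k$, $\sup|V|$ and $\|\s_k(D^2V)^{1/k}\|_{C^{0,1}}$. Given $x\in\Omega$, let $R=\dist(x,\partial\Omega)$ and $V(X)=R^{-\gamma}U((x,0)+RX)$. The first estimate gives $|V|\leqslant C$ in $B_1\subset\R^N$. Also $\s_k(D^2V)^{1/k}=R^{2-\gamma}\psi^{1/k}$ is bounded in $C^{0,1}(B_1)$. Hence $|Du(x)|\leqslant CR^{\gamma-1}$. Since $R\geqslant c(-u(x))^{1/\gamma}$, the second estimate follows.
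\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
We may replace $u$ by $u+t$ and $\Omega$ by a component of $\{u<-t\}$. So we assume that $u$ is $C^4$ near $\overline\Omega$, and, after a translation, that $0\in\Omega$. By \eqref{exponents}, there are $\de\in(0,\de_0]$ and $b>0$, depending only on $N$ and $k$, such that
\begin{equation}\label{delta}
\Big(\frac{k+1}{2k}+(1+C_0)\de\Big)^{-1}\geqslant1+\frac{1+b}\beta.
\end{equation}
Fix $\varepsilon>0$ with $(1+1/b)\varepsilon\ell^2=1/2$. Let $x_0\in\Omega$ be a maximum point of
\[
W=\log H+\beta\log(-u)+\frac\varepsilon2|x|^2,
\]
and put $h=-u(x_0)$. By Lemma \ref{holder}, $h\leqslant C$. It suffices to bound $h^\beta H(x_0)$. We may assume that $H\geqslant1$ and $h^\beta H\geqslant1$ at $x_0$, and that $D^2u(x_0)$ is diagonal.

\textit{Case 1: $\la_k\leqslant\de H$ at $x_0$.} By Corollary \ref{jacobi} and \eqref{Lw} with $w=0$,
\begin{equation}\label{hess2}
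0\geqslant\cL W\geqslant\sum_{i=1}^nF_i\Big[\Big(\frac H{\vartheta_i}-1\Big)\frac{H_i^2}{H^2}-\beta\frac{u_i^2}{u^2}+\varepsilon\Big]-\frac Ch.
\end{equation}
Suppose that $s_i=f/F_i\leqslant\de H$. Then \eqref{theta} and \eqref{delta} give $H/\vartheta_i-1\geqslant(1+b)/\beta$. Since $W_i=0$,
\[
\beta\frac{u_i^2}{u^2}=\frac1\beta\Big(\frac{H_i}H+\varepsilon x_i\Big)^2\leqslant\frac{1+b}\beta\frac{H_i^2}{H^2}+\frac\varepsilon2.
\]
So the bracket in \eqref{hess2} is at least $\varepsilon/2$. For the other indices we have $F_i\leqslant C/H$, and still $H/\vartheta_i\geqslant1$. As $2/\gamma=\beta+1$, Lemma \ref{holder} gives
\[
F_i\frac{u_i^2}{u^2}\leqslant\frac C{Hh^{\beta+1}}\leqslant\frac Ch.
\]
Thus \eqref{hess2} implies $\sum_{i=1}^nF_i\leqslant C/h$. Since $n\geqslant k$, some eigenvalue of $D^2u$ is among $\la_k,\dots,\la_N$. Lemma \ref{sigmak} (3) and (4) therefore give
\[
\frac Ch\geqslant\sum_{i=1}^nF_i\geqslant c\,\s_{k-1}(A)\geqslant cH^{\frac1{k-1}}.
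\]
Hence $h^{k-1}H\leqslant C$, and so $h^\beta H\leqslant C$.

\textit{Case 2: $\la_k>\de H$ at $x_0$.} By Lemma \ref{holder}, the gradient of $(-u)^{1/\gamma}$ is bounded. Let $R=ch^{1/\gamma}$ with $c$ small. Then $\overline B_R(x_0)\subset\Omega$, and in this ball $h/2\leqslant-u\leqslant2h$ and $|Du|\leqslant Ch/R$. There the function $\varphi=\beta\log(-u/h)+\varepsilon|x|^2/2$ satisfies
\[
|\varphi|\leqslant C,\qquad |D\varphi|\leqslant\frac CR,\qquad \cL\varphi\geqslant-C\Big(\frac1h+\frac{H^{k-1}}{R^2}\Big).
\]
Rescale by \eqref{scale}. We have $R\leqslant\ell$ and $\varrho=c^2h^\beta\leqslant C$. By \eqref{scale2}, the hypotheses \eqref{hyp} hold on $G=B_1$. Proposition \ref{maxpoint} gives $\varrho H(x_0)\leqslant C$. This proves \eqref{pog2}.

It remains to show that $\beta\geqslant k-1$ is necessary. Let $m=0$, and for small $t>0$ set
\[
u_t=\frac{c_t}2\,t^{1-k}x_1^2+\frac t2\sum_{i=2}^nx_i^2-t,\qquad
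c_t=\binom{n-1}{k-1}^{-1}\Big(1-\binom{n-1}kt^k\Big).
\]
Then $u_t$ is convex and $\s_k(D^2u_t)=1$. The ellipsoid $\{u_t<0\}$ has diameter $2\sqrt2$. At the origin, $(-u_t)^\beta|D^2u_t|\geqslant c_tt^{\beta+1-k}$, which is unbounded as $t\downarrow0$ if $\beta<k-1$.
\end{proof}

\end{document}
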